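\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Oscr}{\mathcal{O}}
\newcommand{\Nscr}{\mathcal{N}}
\newcommand{\Dscr}{\mathcal{D}}
\newcommand{\Cscr}{\mathcal{C}}
\newcommand{\Escr}{\mathcal{E}}
\newcommand{\Fscr}{\mathcal{F}}
\newcommand{\Prism}{\mathbf{\Delta}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\et}{\mathrm{\acute{e}t}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
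\newtheorem{corollary}[theorem]{Corollary}

\title{On computing $p$-adic \'etale cohomology in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The \'etale cohomology groups of a variety with finite coefficients are finite
Galois modules, and they are known to be computable. The existing algorithms for
the Galois action work with the individual classes, or with the covers they
define, and so take time at least exponential in the Betti numbers. In this paper
we give a deterministic polynomial-time algorithm for
$$T=\H^i_\et(X_{\overline K},\bZ/p^n)$$
as a module over $G_K=\mathrm{Gal}(\overline K/K)$. Here $K$ is a finite extension
of $\bQ_p$ and $X$ is a smooth $\Oscr_K$-scheme, closed in a projective space of
fixed dimension. There is no restriction on $p$, on $i$, on the ramification of
$K$, or on the torsion in the cohomology. When $X$ is only regular and flat, we
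compute the cohomology of $X_K$ itself.

Throughout, $k$ is the residue field of $K$, $W=W(k)$, $\varpi$ is a uniformizer,
and $e$ is the ramification index. We write $E(z)\in W[z]$ for the Eisenstein
polynomial of $\varpi$, scaled by a unit so that $E(0)=p$.

The problem of computing \'etale cohomology efficiently, with its Galois action,
was put forward by Couveignes and Edixhoven~\cite{ce}; see also
\cite[Question~1.1]{jin} and the discussion following it. We solve its local case
at the prime $p$, for varieties with good reduction. We make no claim about
coefficients prime to $p$, or about the action of a global Galois group.

\section{History}

For an abelian variety, $\H^1_\et$ is dual to a group of torsion points, and this
underlies the point-counting algorithms of Schoof~\cite{schoof} and
Pila~\cite{pila}. Their cost is polynomial in the order of the coefficient group
and at least exponential in the dimension. Couveignes, Edixhoven and their
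collaborators~\cite{ce} computed the two-dimensional mod $\ell$ representations
attached to a modular form of level one in time polynomial in $\ell$.

Computability in all degrees was proved by Poonen--Testa--van Luijk~\cite{ptvl} in
characteristic zero and by Madore--Orgogozo~\cite{mo} in general. Explicit
complexity bounds for curves are due to Jin~\cite{jin} and Levrat~\cite{levrat}.
In characteristic zero and fixed dimension, a triangulation gives the underlying
abelian group efficiently, but it does not give the Galois action.

Algorithms which are polynomial in the Betti numbers are available for $p$-adic
cohomology of the special fiber, following Kedlaya~\cite{kedlaya}. Most of them
invert $p$. Booher~\cite{booher} has recently computed integral crystalline
cohomology for a class of curves over finite fields. Starting from a filtered
$(\varphi,N)$-module, Caruso and Lubicz~\cite{cl} find the semisimplified reduction
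of the associated representation in polynomial time. These results do not
determine $T$, because the filtered module records neither the lattice
$\H^i_\et(X_{\overline K},\bZ_p)/\text{torsion}$ nor the torsion.

Prismatic cohomology~\cite{prisms} does determine $T$, but it is built from rings
of infinite rank. Liu--Wang~\cite{lw} used descent along $W\to W[z]$ to calculate
with $\Oscr_K$. Antieau--Krause--Nikolaus~\cite{akn-announcement,akn,akn-delta}
developed this descent for general $\delta$-rings and, by truncating a filtration,
obtained an algorithm for the syntomic cohomology of $\Oscr_K/\varpi^n$. We use
this form of descent, and generators for the Nygaard filtration of the kind
constructed in \cite{lw,akn}. The schemes treated by those computations have
zero-dimensional special fiber. We know of no earlier algorithm for $T$ which is
polynomial in the degree of $X$, even for plane curves.

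\section{New results}

Fix an integer $N$. The input consists of $k$, $E$, $n$, and a list of homogeneous
polynomials over $\Oscr_K$ defining a closed subscheme $X\subseteq\bP^N_{\Oscr_K}$.
Its \emph{size} $\sigma$ is the maximum of $p$, $n$, $[K:\bQ_p]$, the number of
polynomials, and their degrees. Coefficients are given by their $p$-adic digits,
of which our algorithms read polynomially many. Smoothness or regularity of $X$ is
a hypothesis on the input. All algorithms are deterministic, and all polynomial
bounds depend on $N$.

Since $T$ can have exponentially many elements, we must say what the output is.
Let $A=W[[z]]$ with $\varphi(z)=z^p$, and put $d=\varphi(E)$. The map
$\varphi\colon A/E\to A/d$ makes $(A,(d))$ a prism over $\Oscr_K$, and it covers
the final object. Let $A'$ be its self-coproduct. The two maps
$p_0,p_1\colon A\to A'$ are flat. We write $z_r=p_r(z)$ and regard $A'$ as an
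$A$-algebra through $p_0$. For any prism $(D,(d))$ we put
$$\Nscr^jD=\{x\in D:\varphi(x)\in d^jD\}.$$
We will see that $A'/\Nscr^j=\bigoplus_{m<j}(A/E^{j-m})\,\omega_m$ for explicit
elements $\omega_m$.

Suppose that $X$ is smooth over $\Oscr_K$, with $p$-adic completion $\widehat X$.
Let
$$C=\varphi^*\RG_{\Prism}\big(\widehat X/(A,(E))\big),\qquad M=\H^i(C/p^n).$$
The complex $C$ is perfect. The finitely generated $A/p^n$-module $M$ has a
Frobenius $\varphi$, and base change gives a $p_1$-semilinear map
$\theta\colon M\to M\otimes_AA'$ which commutes with $\varphi$.

By Bhatt--Scholze~\cite[\S2 and Cor.~3.7]{crystals}, finite
$\bZ/p^n[G_K]$-modules are equivalent to finitely generated \'etale
$\varphi$-modules over $(A/p^n)[1/z]$ with a $\varphi$-equivariant descent datum
over $(A'/p^n)[1/z_0]$. The equivalence is exact and preserves lengths. By the
\'etale comparison theorem (\cite[Thm.~1.8]{prisms}, \cite[\S4]{crystals}), it
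takes $T$ to $(M[1/z],\varphi,\theta)$. We compute this description of $T$.

\begin{theorem}\label{thm:main}
Let $X$ be smooth over $\Oscr_K$. Given $i$ and $j>2n$, one can compute the finite
$A$-module $M/E^jM$ and the maps
$$\varphi\colon M/E^jM\to M/E^jM,\qquad
\theta\colon M/E^jM\to M\otimes_AA'/\Nscr^j$$
in time polynomial in $\sigma$ and $j$.
\end{theorem}

A polynomial precision $j$ is enough to recover $T$, and the description is
efficient in the following sense.

\begin{theorem}\label{thm:hom}
Let $X_1,X_2\subseteq\bP^N_{\Oscr_K}$ be smooth over $\Oscr_K$, of size at most
$\sigma$, and let $T_r=\H^{i_r}_\et(X_{r,\overline K},\bZ/p^n)$. In time polynomial
in $\sigma$ one can
\begin{enumerate}
\item[(a)] compute the elementary divisors of $T_1$ and $T_2$,
\item[(b)] compute $\Hom_{G_K}(T_1,T_2)$ and the ring $\End_{G_K}(T_1\oplus T_2)$,
\item[(c)] decide whether $T_1$ and $T_2$ are isomorphic $G_K$-modules.
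\end{enumerate}
\end{theorem}

The last theorem allows bad reduction. It applies, for instance, to regular
semistable models.

\begin{theorem}\label{thm:regular}
Let $X$ be regular and flat over $\Oscr_K$, and let $j\geq 2N+3$. The groups
$\H^i_\et(X_K,\mu_{p^n}^{\otimes j})$ can be computed in time polynomial in
$\sigma$ and $j$.
\end{theorem}

\begin{corollary}\label{cor:twists}
For such $X$ and every $j$, the groups $\H^i_\et(X_K,\mu_{p^n}^{\otimes j})$ can be
computed in time polynomial in $\sigma$ and $p^n$.
\end{corollary}

Indeed, $\mu_{p^n}^{\otimes j}$ depends only on $j$ modulo $(p-1)p^{n-1}$.

The proofs have three steps. A Nygaard truncation of a prismatic envelope is a
coherent sheaf, namely a lattice with explicit generators in a rationalized
infinitesimal neighborhood of $X$ (Section~\ref{sec:envelopes}). Its cohomology and
Frobenius are computed by a complex of polynomial rank (Section~\ref{sec:finite}).
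Finally, Frobenius bounds the information lost in truncating
(Sections~\ref{sec:galois} and~\ref{sec:syntomic}). The exponents that result are
large, and we have not implemented the algorithms.

\section{Examples}

\subsection{Jacobians}

Let $X$ be a smooth curve with geometrically connected fibers, and let $J$ be the
Jacobian of $X_K$. Then $T=\H^1_\et(X_{\overline K},\bZ/p^n)$ is the $\bZ/p^n$-dual
of $J[p^n]$, so $J(K)[p^n]=\Hom_{G_K}(T,\bZ/p^n)$. Theorem~\ref{thm:hom} computes
this group, and it decides whether two such Jacobians have isomorphic
$p^n$-torsion. For plane curves of genus $g$ over a fixed $K$, the cost is
polynomial in $g$ and $n$, although $J[p^n]$ has $p^{2gn}$ points.

\subsection{Galois cohomology}

Theorem~\ref{thm:hom} computes $\H^0(G_K,T)=\Hom_{G_K}(\bZ/p^n,T)$. It also
determines $\H^2(G_K,T)$, which is dual to $\Hom_{G_K}(T(-1),\bZ/p^n)$, because
$\H^{i+2}$ of $X\times\bP^1\subseteq\bP^{2N+1}$ is the sum of $T(-1)$ and
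$\H^{i+2}$ of $X$. Tate's Euler characteristic formula then gives the order of
$\H^1(G_K,T)$.

\subsection{Abelian covers}

If $X$ is regular, flat and connected, the case $i=1$, $j=0$ of
Corollary~\ref{cor:twists} determines $\pi_1^{\mathrm{ab}}(X_K)/p^n$. This includes
the covers which are wildly ramified along the special fiber.

\section{Prismatic envelopes}\label{sec:envelopes}

Let $B$ be obtained from a polynomial ring over $W[z]$ by inverting some of the
variables other than $z$, and possibly adjoining all $p$-power roots of some
variables. We let $\varphi$ raise the variables to the $p$th power, so that
$\varphi\colon B\to B$ is finite free. Let $J$ be an ideal which, locally along
$V(p,J)$, is generated by $E$ and a sequence that is regular modulo $(p,E)$. Let
$R$ and $\Cscr$ be the $p$-completions of $B/J$ and $J/(J^2,E)$. Then $R$ is
$p$-torsion-free and $\Cscr$ is a finite projective $R$-module. Put
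$$\Prism=B\{J/E\}^\wedge,\qquad
\Dscr=\Dscr(B,J)=\Prism\otimes_{B,\varphi}B=B\{\varphi(J)/d\}^\wedge.$$
The relative Frobenius $\rho\colon\Dscr\to\Prism$ is a map of $\delta$-$B$-algebras.
Since $\Dscr$ is free over $\Prism$, we have $\Nscr^w\Dscr=\rho^{-1}(E^w\Prism)$.
The following is \cite[Prop.~3.13, Ex.~7.9]{prisms} together with
\cite[\S5.1]{apc}.

\begin{proposition}\label{prop:ht}
The ring $\Dscr$ is $(p,d)$-complete and $(p,d)$ is a regular sequence on it. The
ring $\Prism/E$ has an increasing multiplicative filtration $\Fil_m$ whose
associated graded is the divided power algebra $\Gamma_R(\Cscr)$. For $g\in J$, the
element $g/E$ lies in $\Fil_1$ and has symbol $g$, up to sign. The map $\rho/E^w$
identifies $\gr^w_\Nscr\Dscr$ with $\Fil_w$.
\end{proposition}

For $g\in J$, define $g_{[0]}=g$ and
\begin{equation}\label{eq:recursion}
g_{[r+1]}=\delta(g_{[r]})-\delta(E^{p^r})\frac{\varphi(g_{[r]})}{d^{p^r}}
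=\frac1p\left(E^{p^{r+1}}\frac{\varphi(g_{[r]})}{d^{p^r}}-g_{[r]}^p\right).
\end{equation}
Induction gives $\rho(g_{[r]})=E^{p^r}\delta^r(g/E)$. In particular
$g_{[r]}\in\Nscr^{p^r}\Dscr$, so the next step is defined. If $m=\sum m_rp^r$ in
base $p$, put $g^{\langle m\rangle}=\prod g_{[r]}^{m_r}$; compare \cite[\S3]{akn}.

\begin{lemma}\label{lem:generators}
\begin{enumerate}
\item[(a)] The module $\Nscr^j\Dscr/\Nscr^t\Dscr$ has a finite filtration with one
graded piece $\Gamma^m\Cscr$ for each pair $l,m\geq0$ with $j\leq l+m<t$. If
$\sum m_g=m$, then $E^l\prod_gg^{\langle m_g\rangle}$ represents a unit multiple of
$\prod_g\gamma_{m_g}(g)$ in this piece.
\item[(b)] The map $(B/J^t)^\wedge_p\to\Dscr/\Nscr^t$ is injective, and its
cokernel is killed by $p^{t^3}$.
\item[(c)] If $t>2j+2n$, then $\varphi_j=\varphi/d^j$ takes $\Nscr^t\Dscr$ into
$(p^n,E^{t+1})\Dscr$.
\end{enumerate}
\end{lemma}

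\begin{proof}
For (a), refine the Nygaard filtration by $\Fil_\bullet$. Let $y_r\in\Fil_{p^r}$ be
the class of $\delta^r(g/E)$. The element $\varphi(\delta^r(g/E))$ is in the image
of $\rho$, so its class lies in $\Fil_0$. Hence $py_{r+1}\equiv-y_r^p$ modulo
$\Fil_0$. Now $\gamma_{p^r}(g)^p$ is a unit times $p\gamma_{p^{r+1}}(g)$, and
$\Gamma_R(\Cscr)$ is $p$-torsion-free. By induction the symbol of $y_r$ is a unit
times $\gamma_{p^r}(g)$. Taking products gives (a).

For (b), the source has a corresponding filtration with pieces $E^l\Sym^m\Cscr$.
There are at most $t^2$ pieces, and each map $\Sym^m\Cscr\to\Gamma^m\Cscr$ is
injective with cokernel killed by $m!$, hence by $p^t$.

For (c), the congruence $d\equiv E^p$ modulo $p$ gives
$d^{t-j}\in(p^n,E^{p(t-j-n)})$, and $p(t-j-n)>t$.
\end{proof}

From now on $X$ is regular and flat over $\Oscr_K$, which includes the smooth case.
For $s,u\geq0$ let
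$$S=W[z_0,\ldots,z_u][x^{(r)}_\alpha:0\leq\alpha\leq N,\ 0\leq r\leq s],
\qquad z=z_0,$$
be the multigraded coordinate ring of $(\bP^N_W)^{s+1}\times\bA^{u+1}$. Embed $X$
diagonally, with every $z_r$ mapping to $\varpi$. Its ideal sheaf is defined by
$J=(E,\mathcal G)$, where $\mathcal G$ consists of
\begin{itemize}
\item lifts to $W[z_0][x^{(0)}]$ of the given equations, of degree less than $e$ in
$z_0$,
\item the elements $z_r-z_0$, and
\item the minors $x^{(0)}_\alpha x^{(r)}_\beta-x^{(0)}_\beta x^{(r)}_\alpha$.
\end{itemize}
The scheme $V(E)$ is regular, so $X$ is regularly embedded in it. The conormal
bundle $\Cscr$ has rank at most $c=(s+1)N+u$.

Let $L=\Oscr(1,\ldots,1)$, with sections $\xi_\alpha=\prod_rx^{(r)}_\alpha$. For
nonempty $I\subseteq\{0,\ldots,N\}$, put $\xi_I=\prod_{\alpha\in I}\xi_\alpha$, and
let $B_I$ be the coordinate ring of the open set $\xi_I\neq0$. These open sets
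cover $X$. We write $\Dscr^{s,u}$ for the diagram $I\mapsto\Dscr(B_I,J)$, and
$\check C$ for the alternating \v Cech complex of such a diagram. Both
$\Dscr^{\bullet,u}$ and $\Dscr^{\bullet,\bullet}$ are cosimplicial. The structure
maps are maps of prisms, so they preserve $\Nscr^\star$.

The next proposition is an instance of the descent in~\cite{akn-delta}. We include
a proof.

\begin{proposition}\label{prop:descent}
\begin{enumerate}
\item[(a)] If $X$ is smooth, then $\Tot\check C(\Nscr^\star\Dscr^{\bullet,0})$ is
$C$ with its Nygaard filtration. Moreover
$\Tot\check C(\Dscr^{\bullet,1})=C\otimes_AA'$, and the substitution $z\mapsto z_1$
induces $\theta$.
\item[(b)] The filtered complex $\Tot\check C(\Nscr^\star\Dscr^{\bullet,\bullet}\{j\})$
is the absolute prismatic cohomology of $\widehat X$ in Breuil--Kisin twist $j$,
with its Nygaard filtration.
\end{enumerate}
Both identifications respect Frobenius.
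\end{proposition}

\begin{proof}
We work on one chart, with rings $B^\bullet$ and envelopes $\Dscr^\bullet$. Each
$\Dscr^s$ is a prism over $R$ through $\varphi\colon B^s/J\to\Dscr^s/d$. A map from
it to a prism $(D,I)$ over $R$ is the same as a $\delta$-map $\alpha\colon B^s\to D$
such that $\alpha\varphi$ lifts $B^s\to R\to D/I$. It follows that $\Dscr^\bullet$
is the \v Cech nerve of $\Dscr^0$. This holds in the site relative to $(A,(d))$ or
$(A',(d))$ in case (a), and in the absolute site in case (b). Similarly
$A'=\Dscr(W[z_0,z_1],(E,z_1-z_0))$, and $\Dscr^{s,1}$ is the completed base change
of $\Dscr^{s,0}$ to $A'$. So the second sentence of (a) follows from the first.

Let $B^s_\infty$ be obtained by adjoining all $p$-power roots of the variables,
excluding $z$ in case (a). Put $\Dscr^s_\infty=\Dscr(B^s_\infty,J)$ and
$R^s_\infty=(R\otimes_{B^s}B^s_\infty)^\wedge$. Then $R^\bullet_\infty$ is the
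completed \v Cech nerve of a quasisyntomic cover of $R$. The filtered complexes in
the statement are, by their construction through quasisyntomic descent, the
totalizations of $\Nscr^\star\Dscr^\bullet_\infty$ and its twists
(\cite[\S\S7, 15]{prisms}, \cite[\S2.1]{bm}). We must therefore compare
$\Dscr^\bullet$ with $\Dscr^\bullet_\infty$.

The prism $\Dscr^0_\infty$ covers the final object \cite[Prop.~7.11]{prisms}, hence
so does $\Dscr^0$. The comparison is thus an equivalence on $\Nscr^0$. Let
$G^\bullet$ be $\gr^w_\Nscr\Dscr^\bullet$, twisted in case (b). It is a cosimplicial
finite projective $R$-module. By Proposition~\ref{prop:ht}, the corresponding object
for $\Dscr^\bullet_\infty$ is the diagonal of the bicosimplicial module
$G^\bullet\otimes_RR^\bullet_\infty$. The Eilenberg--Zilber theorem and flat
descent identify its totalization with $\Tot G^\bullet$. Induction on $w$ gives the
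equivalence on each $\Nscr^w$.
\end{proof}

Put $\omega_m=(z_1-z_0)^{\langle m\rangle}$. Passing from $u=0$ to $u=1$ adds a free
summand generated by $z_1-z_0$ to $\Cscr$. Lemma~\ref{lem:generators}(a) therefore
gives
\begin{equation}\label{eq:taylor}
A'/\Nscr^t=\bigoplus_{m<t}(A/E^{t-m})\,\omega_m,\qquad
\Dscr^{\bullet,1}/\Nscr^t=\bigoplus_{m<t}(\Dscr^{\bullet,0}/\Nscr^{t-m})\,\omega_m.
\end{equation}

\section{The finite model}\label{sec:finite}

We only need cohomology in degrees at most $2N+2$, so we may assume
$s,u\leq2N+3$. The number of variables of $S$ is then bounded. Fix $t\geq2$. We
call an integer \emph{small} if its absolute value is bounded by a polynomial in
$\sigma$ and $t$ which depends only on $N$.

By Lemma~\ref{lem:generators}, the modules $\Nscr^j\Dscr(B_I,J)/\Nscr^t$ glue to a
$W$-flat coherent sheaf $\Fscr^j$ on the $p$-completion of the projective
$W$-scheme $V(J^t)$. By formal GAGA we regard it as algebraic.
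Formula~\eqref{eq:recursion} shows that
$(x^\beta g)_{[r]}=x^{p^r\beta}g_{[r]}$ for a Laurent monomial $x^\beta$. So if
$g\in J$ has multidegree $\mathbf b$, then $g^{\langle m\rangle}$ is a global section
of $\Fscr^0(m\mathbf b)$. A \emph{standard monomial} of weight $l+\sum m_g$ is a
product
$$E^l\prod_{g\in\mathcal G}g^{\langle m_g\rangle}$$
in which at most $c$ of the $m_g$ are nonzero. Because $c$ is bounded, the number
of standard monomials of weight less than $t$ is small.

\begin{proposition}\label{prop:regularity}
There is a small $a_0$ such that the following hold for $a\geq a_0$ and
$0\leq j<t$.
\begin{enumerate}
\item[(a)] The sheaf $\Fscr^j\otimes L^a$ has no higher cohomology. Its module
$\Lambda^j_a$ of global sections is spanned over $W$ by the elements
$z^\gamma x^\beta\mu$ of multidegree $(a,\ldots,a)$, where $\gamma<e$ and $\mu$ is a
standard monomial with weight in $[j,t)$.
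\item[(b)] The $W$-module $P_a=(S/J^t)_{(a,\ldots,a)}$ is free, and
$P_a\subseteq\Lambda^0_a\subseteq p^{-t^3}P_a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q$ be the polynomial ring over $k$ on the $(N+1)^{s+1}$ Segre coordinates. Call
a graded $Q$-module small if it has a presentation with a small number of
generators, and with generators and relations in small degrees. Since $Q$ has a
bounded number of variables, a small module has small Castelnuovo--Mumford
regularity \cite[Thm.~3.5]{cfn}. Its syzygies are then generated in small degrees,
in which free modules of small rank have small dimension. Hence kernels, images and
cokernels of maps between small modules are small. We apply these operations only a
bounded number of times in succession.

For a multigraded module, call the sum of the components of multidegree
$(a,\ldots,a)$ its diagonal. The diagonal of
$S/(p,(E,z_1-z_0,\ldots,z_u-z_0)^t)$ is free of small rank over the Segre ring, so
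it is small. The ideals $J$, $(J^2,E)$ and $J^t$ are generated in small multidegrees.
Therefore the diagonal $\overline R$ of $S/(p,J)$ is small, as are the diagonals of
$S/(p,J^t)$ and of $(p,J)/(p,E,J^2)$. By flatness of $X$, the last of these, which
we call $\overline C$, has associated sheaf $\Cscr/p$.

Fix $m<t$ and let $\Escr=\Gamma^m(\Cscr/p)$. Locally, $\Cscr$ is generated by at most
$c$ elements of $\mathcal G$. Hence $\Escr$ is generated by the products
$\prod\gamma_{m_g}(g)$ with at most $c$ factors. Multiplying them by all monomials
of suitable multidegree gives a surjection
$$\textstyle\bigoplus L^{-b}\longrightarrow\Escr$$
on $X\otimes\bF_p$, in which $b$ and the number of summands are small.

The module $\Hom_{\overline R}(\overline C,\overline R)$ is a kernel of a map of
small modules. So a small twist of $(\Cscr/p)^\vee$ is generated by a small number
of sections. The monomials of degree $m$ involving at most $c$ of these sections
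generate a twist of $\Sym^m((\Cscr/p)^\vee)=\Escr^\vee$. Dualizing gives an injection
$$\textstyle\Escr\longrightarrow\bigoplus L^{b'},$$
again with $b'$ and the number of summands small. We can enlarge $b'$ by multiplying
by powers of the $\xi_\alpha$, so we may assume that $b+b'$ exceeds the regularity
of $\overline R$.

The composite of these two maps is then a matrix over $\overline R$. Its image is a
small module with sheaf $\Escr$. In degrees $a$ beyond its regularity, this module
agrees with $\H^0(\Escr\otimes L^a)$, and the higher cohomology vanishes. By
flatness and Nakayama's lemma, $\Gamma^m\Cscr\otimes L^a$ also has no higher
cohomology, and its sections are spanned by the elements
$z^\gamma x^\beta\prod\gamma_{m_g}(g)$. The bound on $a$ is uniform in $m<t$. Part
(a) now follows from Lemma~\ref{lem:generators}(a).

For (b), let $\Oscr_t$ be the structure sheaf of $V(J^t)$, which is $W$-flat. Take
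$a$ beyond the regularity of the diagonal of $S/(p,J^t)$. Then
$P_a\to\H^0(\Oscr_t\otimes L^a)$ is an isomorphism modulo $p$. The target is free and
the source is finitely generated, so it is an isomorphism. Now apply
Lemma~\ref{lem:generators}(b).
\end{proof}

\begin{proposition}\label{prop:matrices}
For small $a\geq a_0$, the groups $\Lambda^j_a/p^n$ can be computed in polynomial
time. So can the maps between them given by substitution of variables, by products,
and by lowering $j$ or $t$. If $t>2j+2n$, so can
$\varphi_j\colon\Lambda^j_a/p^n\to\Lambda^0_{pa}/p^n$.
\end{proposition}

\begin{proof}
Linear algebra over $\bZ/p^\nu$ takes polynomial time when $\nu$ and the matrix
sizes are small. The same is true of computing the Frobenius of $W/p^\nu$. The ideal
$J^t$ is computed in the relevant multidegrees by multiplying by its generators $t$
times, reducing the spanning set after each step. Thus we can find a basis of the
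free $\bZ/p^\nu$-module $P_a/p^\nu$ for any small $\nu$, using the input only modulo
$p^\nu$.

Put $\Pi_r=\prod_{l=1}^r\varphi^l(E)^{p^{r-l}}$ and $e_r=(p^r-1)/(p-1)$.
By~\eqref{eq:recursion}, $p^{e_r}\Pi_rg_{[r]}$ is the polynomial $G_r\in S$ defined by
$$G_0=g,\qquad
G_{r+1}=p^{(p-1)e_r}E^{p^{r+1}}\varphi(G_r)-\varphi^{r+1}(E)\,G_r^p.$$
For $p^r<t$ its degree is small. So each spanning element $y$ in
Proposition~\ref{prop:regularity}(a) is a computable polynomial of small degree,
divided by a small power of $p$ and by a small number of factors $\varphi^l(E)$ with
$l\geq1$ and $p^l$ small. The same is true of $\varphi_j(y)$.

For $l\geq1$ the element $\varphi^l(E)$ is $E^{p^l}$ plus $p$ times a unit of $A$.
It therefore divides $p^t$ in $A/E^t$. Hence, for a small $\kappa$, we can compute
$p^\kappa y$ and $p^\kappa\varphi_j(y)$ in $P_a$ and $P_{pa}$ to any small precision.
Since these modules are free, we get the coordinates of $y$ and $\varphi_j(y)$ to
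any small precision.

By Proposition~\ref{prop:regularity}(b), $\Lambda^0_a/p^n$ is a subquotient of
$p^{-t^3}P_a/p^nP_a$, and we now know generators for it. The quotient
$\Lambda^0_a/\Lambda^j_a$ is torsion-free, so $\Lambda^j_a/p^n$ is the subgroup of
$\Lambda^0_a/p^n$ spanned over $W$ by its listed generators. Substitutions, products
and changes of $t$ are induced by the same operations on $P_a[1/p]$. The map
$\varphi_j$ is well defined by Lemma~\ref{lem:generators}(c). It is semilinear over
$W$, and we have computed it on generators.
\end{proof}

Let $\mathrm K^j_a$ be the Koszul complex
$$\bigoplus_{|I|=1}\Lambda^j_a\longrightarrow\bigoplus_{|I|=2}\Lambda^j_{2a}
\longrightarrow\cdots\longrightarrow\bigoplus_{|I|=N+1}\Lambda^j_{(N+1)a}$$
on $\xi_0^a,\ldots,\xi_N^a$, placed in degrees $0,\ldots,N$.

\begin{proposition}\label{prop:model}
For $a\geq a_0$, dividing the $I$-component by $\xi_I^a$ gives a quasi-isomorphism
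$\mathrm K^j_a/p^n\to\check C(\Fscr^j)/p^n$. The coface maps and, for $t>2j+2n$, the
map $\varphi_j$ lift to computable maps of these finite complexes. The lifts satisfy
the same identities as the original maps.
\end{proposition}

\begin{proof}
The $\xi_\alpha$ have no common zero on $X$. So the Koszul complex of sheaves is a
resolution of $\Fscr^j$, and it maps to the \v Cech resolution. Its terms are acyclic
by Proposition~\ref{prop:regularity}. Everything is $W$-flat, which proves the first
claim.

A coface map which omits the $r$th projective factor lifts to the same substitution
of variables, followed by multiplication by $\prod_{\alpha\in I}(x^{(r)}_\alpha)^a$
on the $I$-component. The map $\varphi_j$ lifts termwise to
$\mathrm K^j_a/p^n\to\mathrm K^0_{pa}/p^n$. The inclusion $\Fscr^j\to\Fscr^0$ lifts
to a map $\iota$ with the same source and target, given by multiplication by
$\xi_I^{(p-1)a}$. These formulas satisfy the coface identities, and $\varphi_j$ and
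$\iota$ commute with the cofaces fixing $z_0$. The remaining coface is treated with
its twist in Section~\ref{sec:syntomic}. Computability is
Proposition~\ref{prop:matrices}.
\end{proof}

Totalizations are computed by alternating sums of cofaces, so codegeneracies are
not needed.

\section{The Galois module}\label{sec:galois}

In this section $X$ is smooth, and we write $A_n=A/p^n$. We use two consequences of
the fact that $X$ has relative dimension at most $N$
(\cite[Thm.~15.3, Cor.~15.5]{prisms}, \cite[\S5.2]{apc}).
\begin{enumerate}
\item[(i)] Multiplication by $E$ is an equivalence $\Nscr^wC\to\Nscr^{w+1}C$ for
$w\geq N$.
\item[(ii)] There is a map $C\to\varphi^*C$ whose two composites with the Frobenius
$\varphi^*C\to C$ are multiplication by $d^N$.
\end{enumerate}
Put $\eta=pe(N+n)$, so that $d^N$ divides $z^\eta$ in $A_n$. In $A_n$, moreover,
$z^r$ divides $E^{r+n}$ and $E^r$ divides $z^{e(r+n)}$. So $z$-adic and $E$-adic
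precision are interchangeable at polynomial cost.

Say that a finitely generated $A_n$-module $Y$ has \emph{height at most $b$} if there
are linear maps $\varphi^*Y\to Y$ and $Y\to\varphi^*Y$ whose composites are both
$z^b$. By (ii), each $\H^i(C/p^n)$ has height at most $\eta$. Estimates like the next
one are standard for Breuil--Kisin modules; see \cite{liu,li-liu}.

\begin{lemma}\label{lem:torsion}
\begin{enumerate}
\item[(a)] Let $m\geq0$ be minimal with $z^mY=0$. If $z^{m+b}$ kills $\varphi^*Y$,
then $m\leq b$.
\item[(b)] If $Y$ has height at most $b$, then $z^b$ kills its $z$-power torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\varphi^*Y=\bigoplus_{r<p}Y\otimes z^r$. So in (a),
$z^{\lfloor(m+b)/p\rfloor}$ kills $Y$, and hence $m+b\geq pm$. For (b), let $Y'$ be the
torsion submodule. The kernel of $\varphi^*Y'\to Y'$ is killed by $z^b$, so (a)
applies to $Y'$.
\end{proof}

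\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q_t=(C/\Nscr^tC)/p^n$. Propositions~\ref{prop:descent} and~\ref{prop:model}
compute the $A$-modules $\H^i(Q_t)$ and their transition maps. For $t>2n$ they also
compute Frobenius, as $\iota^{-1}\varphi_0$ on cohomology.

Let $M^{(t)}$ be the image of $M$ in $\H^i(Q_t)$, and put $b=\eta+n$. We claim that
\begin{equation}\label{eq:image}
M^{(t)}=\mathrm{im}\big(\H^i(Q_{t+b+N})\to\H^i(Q_t)\big).
\end{equation}
One inclusion is clear. For the other, take a class in $\H^i(Q_{t+b+N})$ and let
$y\in\H^{i+1}(\Nscr^{t+b+N}C/p^n)$ be its boundary. By (i), $y=E^{t+b}y'$ with
$y'\in\H^{i+1}(\Nscr^NC/p^n)$. Let $y''$ be the image of $y'$ in $\H^{i+1}(C/p^n)$.
Since $y$ is a boundary, $E^{t+b}y''=0$. Lemma~\ref{lem:torsion} gives $E^by''=0$.
The image of $y$ in $\H^{i+1}(\Nscr^tC/p^n)$ is obtained from $E^by''$ by applying
$E^t\colon C\to\Nscr^tC$, so it vanishes. Thus the image of our class in $\H^i(Q_t)$
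lifts to $M$. This proves~\eqref{eq:image}.

By (i), the kernel of $M\to M^{(t)}$ lies in $E^{t-N}M$ for $t\geq N$. Take $t=j+N$.
Then $M/E^jM=M^{(t)}/E^jM^{(t)}$, which we have computed along with its Frobenius.

It remains to find $\theta$. The substitution $z\mapsto z_1$ and the
decomposition~\eqref{eq:taylor} give a computable map
$$\H^i(Q_t)\longrightarrow\bigoplus_{m<t}\H^i(Q_{t-m})\,\omega_m.$$
For $x\in M$, write $\theta(x)=\sum_m\theta_m(x)\omega_m$ modulo $\Nscr^t$, where
$\theta_m(x)\in M/E^{t-m}M$. By Proposition~\ref{prop:descent}(a), the $m$th
component of the image of $x$ is the class of $\theta_m(x)$ in $M^{(t-m)}$. For $m<j$
this determines $\theta_m(x)$ modulo $E^{t-m-N}M=E^{j-m}M$. These are exactly the
components of $\theta(x)$ modulo $\Nscr^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
(a) For $b\leq n$, the module $Y=M/p^bM$ has height at most $\eta$. So $z^\eta Y$ has
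no $z$-torsion. Any finitely generated $A_n$-module without $z$-torsion has a finite
filtration by free $k[[z]]$-modules, given by the kernels of the powers of $p$. Hence
$$\mathrm{length}(T/p^bT)=\mathrm{length}_{A[1/z]}Y[1/z]
=\mathrm{length}_W(z^\eta Y/z^{\eta+1}Y).$$
Theorem~\ref{thm:main} computes the right side. These numbers determine the
elementary divisors of $T$.

(b) Let $M_1$ and $M_2$ be the modules attached to $T_1$ and $T_2$, divided by their
$z$-power torsion. They inherit $\varphi$, $\theta$ and property (ii). For any $r$,
the image in $M/z^r$ of the torsion of $M$ is the image of the kernel of $z^\eta$ on
$M/z^{r+\eta}$. So Theorem~\ref{thm:main} holds for these quotients too. We must find
the linear maps $f\colon M_1[1/z]\to M_2[1/z]$ which commute with $\varphi$ and
$\theta$.

\emph{Linear maps.} Put $H=\Hom_{A_n}(M_1,M_2)$. Since $\varphi$ is flat,
$\Ext^1_{A_n}(M_1,M_2)$ has height at most $2\eta$. Consider the exact sequences
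$$0\to H/z^r\to\Hom(M_1/z^r,M_2/z^r)\to\Ext^1_{A_n}(M_1,M_2)[z^r]\to0.$$
Reduction from level $r+2\eta$ to level $r$ acts on the last term by $z^{2\eta}$,
which is zero by Lemma~\ref{lem:torsion}. So $H/z^r$ is the image of reduction on the
middle terms, and it is computable.

\emph{Frobenius.} Let $F_1$ and $F_2$ be the linearized Frobenius maps. For
$f\in H[1/z]$ put $\Phi(f)=F_2\circ\varphi^*f\circ F_1^{-1}$, and let
$V=\ker(1-\Phi)$. We have $\Phi(z^aH)\subseteq z^{pa-\eta}H$. Therefore $1-\Phi$ is
bijective on $z^aH$ for $a>\eta$.

If $f\in V$ and $m\geq0$ is minimal with $z^mf\in H$, then
$z^{m+\eta}\varphi^*f=z^\eta F_2^{-1}(z^mf)F_1$ is integral.
Lemma~\ref{lem:torsion}(a), applied to $(f(M_1)+M_2)/M_2$, gives $m\leq\eta$. Thus
$g=z^\eta f$ lies in $H$.

Fix $a>\eta$ and put $r=a+(p+1)\eta$. Consider the condition
\begin{equation}\label{eq:frob}
z^{(p-1)\eta}g(\varphi x)\equiv\varphi(gx)\pmod{z^rM_2}\qquad(x\in M_1)
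\end{equation}
on $g\in H/z^r$. It is additive in $g$, and it holds for $g\in z^\eta V$. Conversely,
suppose $g\in H$ satisfies it, and put $f=z^{-\eta}g$. Then $(1-\Phi)f\in z^aH$, so
$f$ is congruent modulo $z^aH$ to a unique element of $V$. It follows that
$f\mapsto z^\eta f$ identifies $V$ with the image in $H/z^{a+\eta}$ of the group of
solutions of~\eqref{eq:frob}. So we can compute $V$, and its elements to any
polynomial precision.

\emph{Descent.} Put $M_2'=M_2\otimes_AA'$. It is a finite extension of copies of
$A'/p$, so it has no $d$-torsion and is $d$-adically complete and separated. In
$A'/p^n$, the element $p_1(d)$ is a unit multiple of $d$, and both $z_0$ and $z_1$
divide $d^n$. For $f\in V$, the defect
$$\partial f=\theta f-(f\otimes1)\theta\colon M_1\to M_2'[1/d]$$
is $p_1$-semilinear and commutes with $\varphi$. With $g=z^\eta f$ we have
\begin{equation}\label{eq:defect}
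(z_0z_1)^\eta\,\partial f(x)=z_0^\eta\,\theta(gx)-z_1^\eta\,(g\otimes1)\theta(x)
\in M_2'.
\end{equation}
Let $j=2p\eta n+2N+2n+1$. We claim that $\partial f=0$ as soon as~\eqref{eq:defect}
vanishes in $M_2\otimes_AA'/\Nscr^j$ for all $x$.

Indeed, applying $\varphi$ then gives
$(z_0z_1)^{p\eta}\partial f(\varphi x)\in d^jM_2'$. By (ii), $d^NM_1$ lies in the
span of $\varphi(M_1)$. Hence $\partial f(M_1)\subseteq d^bM_2'$ for
$b=j-2p\eta n-N>N+2n$. Whenever this inclusion holds for some $b>N+2n$, the same
argument gives
$$\partial f(M_1)\subseteq d^{-N}\varphi(d)^bM_2'\subseteq d^{p(b-n)-N}M_2',$$
and $p(b-n)-N>b$. Since $M_2'$ is separated, $\partial f=0$.

The vanishing of~\eqref{eq:defect} modulo $\Nscr^j$ is an additive condition on $f$,
and it only involves the data of Theorem~\ref{thm:main} at precision $j$. This
computes $\Hom_{G_K}(T_1,T_2)$ as a subgroup of $V$. The same argument applies to
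endomorphisms of $M_1\oplus M_2$. Composition is given by
$(g,g')\mapsto z^{-\eta}gg'$, which loses $\eta$ digits of $z$-adic precision. So we
also obtain the multiplication table of $\mathcal R=\End_{G_K}(T_1\oplus T_2)$.

(c) Let $\epsilon_1,\epsilon_2\in\mathcal R$ be the two projectors. Then
$T_1\cong T_2$ if and only if $\epsilon_1\mathcal R\cong\epsilon_2\mathcal R$ as right
$\mathcal R$-modules. Isomorphism of finite modules over a finite ring, given by
additive generators and structure constants, is decidable in deterministic
polynomial time~\cite{ct}.
\end{proof}

\section{Regular models}\label{sec:syntomic}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
The groups vanish for $i>2N+2$, so we may assume $i<j$. Since $X$ is regular and
flat, the syntomic complex $\bZ/p^n(j)_X$ maps to the derived direct image of
$\mu_{p^n}^{\otimes j}$ from $X_K$ with cone in degrees at least $j$
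\cite[Thm.~1.8]{bm}. By proper base change, the cohomology of $\bZ/p^n(j)_X$ is the
syntomic cohomology of $\widehat X$ in the sense of~\cite{bms2}. By
Proposition~\ref{prop:descent}(b), we must therefore compute $\H^i$ of the fiber of
\begin{equation}\label{eq:syntomic}
\mathrm{can}-\varphi\colon\Tot\check C(\Nscr^j\Dscr^{\bullet,\bullet}\{j\})/p^n
\longrightarrow\Tot\check C(\Dscr^{\bullet,\bullet}\{j\})/p^n.
\end{equation}

We first trivialize the twist. The Frobenius of the invertible module $A\{1\}$ is an
isomorphism $\varphi^*A\{1\}\cong d^{-1}A\{1\}$. Setting $z=0$ gives the crystalline
prism $(W,(p))$, whose twist has a generator on which Frobenius acts by $1/p$
\cite[\S\S2.5--2.6]{apc}. Since $d(0)=p$, a lift $\varepsilon$ of this generator
satisfies $\varphi(\varepsilon)=yd^{-1}\varepsilon$ with $y\equiv1$ modulo $z$. After
multiplying $\varepsilon$ by $\prod_{r\geq0}\varphi^r(y)$, we may assume $y=1$.

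Trivialize every $\Dscr^{s,s}\{j\}$ by $\varepsilon^j$, using $z_0$. The Frobenius
in~\eqref{eq:syntomic} becomes $\varphi_j$. All cofaces but the zeroth preserve the
trivialization. The zeroth is multiplied by $v^j$, where the unit $v\in A'$ is defined
by $p_1(\varepsilon)=v\,p_0(\varepsilon)$. This unit maps to $1$ under the diagonal
$A'\to A$, and
\begin{equation}\label{eq:cocycle}
v=\lambda\,\varphi(v),\qquad\lambda=p_1(d)/d=\varphi_1(E(z_1)).
\end{equation}

Put $t=2j+2n+1$. Proposition~\ref{prop:matrices}, with $N=0$, computes the ring
$A'/(p^n,\Nscr^t)$, its Frobenius and $\lambda$. Let $\mathfrak a$ be the image in
this ring of the kernel of the diagonal. That kernel is a $\delta$-ideal contained in
$\Nscr^1$. So $\varphi^r(\mathfrak a)\subseteq p\mathfrak a$ when $p^r\geq t$, and
$\varphi$ is nilpotent on $\mathfrak a$. Hence~\eqref{eq:cocycle} has only one
solution in $1+\mathfrak a$, and linear algebra finds $v$ modulo $(p^n,\Nscr^t)$.

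Next we truncate, as in \cite[Lem.~7.22]{bms2}. By Lemma~\ref{lem:generators}(c), the
$r$th iterate of $\varphi_j$ takes $\Nscr^t\Dscr/p^n$ into $E^{t+r}(\Dscr/p^n)$ for
$r\geq1$. The ring $\Dscr/p^n$ is $E$-adically complete, so $1-\varphi_j$ is bijective
on $\Nscr^t\Dscr/p^n$. We may thus divide both sides of~\eqref{eq:syntomic} by
$\Nscr^t$ without changing the fiber.

By Proposition~\ref{prop:model}, that fiber is the fiber of
$$\iota-\varphi_j\colon\Tot\mathrm K^j_a/p^n\longrightarrow\Tot\mathrm K^0_{pa}/p^n,$$
where the zeroth cofaces are multiplied by $v^j$. Equation~\eqref{eq:cocycle} says
exactly that $\varphi_j$ commutes with these twisted cofaces. Only cosimplicial
degrees $s\leq i+1$ contribute to $\H^i$, and in this range we can take one small value
of $a$. The terms then have polynomial rank over $\bZ/p^n$, and
Proposition~\ref{prop:matrices} computes the differentials in polynomial time. Their
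cohomology is found by linear algebra.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{akn-announcement} B.~Antieau, A.~Krause, and T.~Nikolaus, \emph{On the
$\mathrm K$-theory of $\bZ/p^n$ -- announcement}, arXiv:2204.03420.

\bibitem{akn} B.~Antieau, A.~Krause, and T.~Nikolaus, \emph{On the $\mathrm K$-theory
of $\bZ/p^n$}, arXiv:2405.04329.

\bibitem{akn-delta} B.~Antieau, A.~Krause, and T.~Nikolaus, \emph{Prismatic cohomology
relative to $\delta$-rings}, preprint, 2023.

\bibitem{apc} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology},
arXiv:2201.06120.

\bibitem{bm} B.~Bhatt and A.~Mathew, \emph{Syntomic complexes and $p$-adic \'etale Tate
twists}, Forum Math. Pi \textbf{11} (2023).

\bibitem{bms2} B.~Bhatt, M.~Morrow, and P.~Scholze, \emph{Topological Hochschild
homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem{prisms} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann.
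of Math. \textbf{196} (2022).

\bibitem{crystals} B.~Bhatt and P.~Scholze, \emph{Prismatic $F$-crystals and
crystalline Galois representations}, Camb. J. Math. \textbf{11} (2023).

\bibitem{booher} J.~Booher, \emph{Computing crystalline cohomology and $p$-divisible
groups for curves over finite fields}, arXiv:2601.14006.

\bibitem{cl} X.~Caruso and D.~Lubicz, \emph{Semi-simplified modulo $p$ of semi-stable
representations: an algorithmic approach}, arXiv:1309.4194.

\bibitem{cfn} M.~Chardin, A.~L.~Fall, and U.~Nagel, \emph{Bounds for the
Castelnuovo--Mumford regularity of modules}, Math. Z. \textbf{258} (2008).

\bibitem{ct} I.~Cioc\u{a}nea-Teodorescu, \emph{The module isomorphism problem for
finite rings and related results}, arXiv:1512.08365.

\bibitem{ce} J.-M.~Couveignes and B.~Edixhoven (eds.), \emph{Computational aspects of
modular forms and Galois representations}, Ann. of Math. Stud. 176, Princeton, 2011.

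\bibitem{jin} J.~Jin, \emph{Explicit computation of the first \'etale cohomology on
curves}, arXiv:1707.08825.

\bibitem{kedlaya} K.~S.~Kedlaya, \emph{Counting points on hyperelliptic curves using
Monsky--Washnitzer cohomology}, J. Ramanujan Math. Soc. \textbf{16} (2001).

\bibitem{levrat} C.~Levrat, \emph{Computing the cohomology of constructible \'etale
sheaves on curves}, arXiv:2306.03283.

\bibitem{li-liu} S.~Li and T.~Liu, \emph{On the $u^\infty$-torsion submodule of
prismatic cohomology}, Compos. Math. \textbf{159} (2023).

\bibitem{lw} R.~Liu and G.~Wang, \emph{Topological cyclic homology of local fields},
Invent. Math. \textbf{230} (2022).

\bibitem{liu} T.~Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of
Fontaine}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007).

\bibitem{mo} D.~A.~Madore and F.~Orgogozo, \emph{Calculabilit\'e de la cohomologie
\'etale modulo $\ell$}, Algebra Number Theory \textbf{9} (2015).

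\bibitem{pila} J.~Pila, \emph{Frobenius maps of abelian varieties and finding roots of
unity in finite fields}, Math. Comp. \textbf{55} (1990).

\bibitem{ptvl} B.~Poonen, D.~Testa, and R.~van Luijk, \emph{Computing N\'eron--Severi
groups and cycle class groups}, Compos. Math. \textbf{151} (2015).

\bibitem{schoof} R.~Schoof, \emph{Elliptic curves over finite fields and the
computation of square roots mod $p$}, Math. Comp. \textbf{44} (1985).

\end{thebibliography}

\end{document}
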